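\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\set}[2]{\{\, #1 \mid #2 \,\}}
\newcommand{\Phase}{\textsc{Phase}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\MSF}{\mathrm{MSF}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title{A Nearly Cubic Strongly Polynomial Algorithm\\ for the Linear Arrow-Debreu Market}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a strongly polynomial algorithm that computes an exact equilibrium of a linear Arrow-Debreu market with $n$ agents, each owning one good, in an expected number of $O(n^3\log^6 n)$ arithmetic operations. The best published strongly polynomial bound is $O(n^{10}\log^2 n)$, due to Garg and V\'egh. For dense markets with integral utilities bounded by $U$, even the best published weakly polynomial bound is $O(n^4\log(nU))$. For $n$ agents and goods and arbitrary endowments with $k$ nonzero entries, our bound is $\tO(n^2k)$. The algorithm combines a scaling auction, a rule by which the agents learn which goods to bid on, and a search that skips all but $O(n\log n)$ ranges of precision.
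\end{abstract}

\section{Introduction}

In the exchange market of Walras~\cite{Walras}, agents bring divisible goods to a market, sell them at the going prices, and use the proceeds to buy the bundles they like best. Prices are in equilibrium if supply meets demand for every good. The market is called linear if the utility functions are linear.

We show that an exact equilibrium of a linear market can be found in nearly cubic time, whatever the size of the utilities. In the standard form of the model, where every agent owns one good, our algorithm performs $O(n^3\log^6 n)$ arithmetic operations in expectation (Theorem~\ref{main}). This lowers the exponent of the strongly polynomial bound from ten to three. Up to logarithmic factors, it is the cost of the Hungarian method for the assignment problem.

We work with general endowments. There is a set $B$ of agents and a set $C$ of goods, and $n=\abs{B}+\abs{C}$. Agent $i$ owns $a_{ji}$ units of good $j$ and derives utility $u_{ij}$ from each unit of it. All these numbers are nonnegative integers, and $U$ is the largest of them. An \emph{equilibrium} consists of prices $p_j>0$ and payments $f_{ij}\ge 0$ with the following properties.
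\begin{itemize}
\item Every good is paid for in full: $\sum_i f_{ij}=\sum_i a_{ji}p_j$ for $j\in C$.
\item Every agent spends its income: $\sum_j f_{ij}=\sum_j a_{ji}p_j$ for $i\in B$.
\item Agents buy only best goods: if $f_{ij}>0$, then $j$ maximizes $u_{ij}/p_j$.
\end{itemize}
The \emph{market graph} has node set $B\cup C$, a \emph{utility edge} $(i,j)$ whenever $u_{ij}>0$, and an \emph{ownership edge} $(j,i)$ whenever $a_{ji}>0$. Let $m$ and $k$ be the numbers of utility and ownership edges. In the standard form, $k=n/2$. As in~\cite{DGM,CM,GV}, we assume that the market graph is strongly connected; see~\cite{Jain,DGV} for the reduction to this case.

Arrow and Debreu~\cite{AD} proved that equilibria exist for a broad class of concave utilities. Gale~\cite{Gale} characterized the linear markets that have an equilibrium; strongly connected markets are among them. Eaves~\cite{Eaves} found a finite algorithm. Jain~\cite{Jain} obtained polynomial time with the ellipsoid method, Ye~\cite{Ye} with an interior point method, and Duan and Mehlhorn~\cite{DM} with a combinatorial algorithm. Duan, Garg, and Mehlhorn~\cite{DGM} reduced the cost of the combinatorial approach to $O(n^6\log^2(nU))$ arithmetic operations, and Chaudhury and Mehlhorn~\cite{CM} extended it to general endowments. The cutting plane method of Jiang, Lee, Song, and Wong~\cite{JLSW} needs $O(mn^2\log(nU))$ operations. Garg and V\'egh~\cite{GV} answered a question of~\cite{DM} by giving a strongly polynomial algorithm. It needs $O(n^{10}\log^2 n)$ operations for the standard form.

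All bounds just quoted count arithmetic operations, and so does ours. The numbers in our algorithm have polynomial length, but we have not tried to keep them short and claim no new bound on bit operations. Unlike the algorithm of~\cite{GV}, ours is randomized. Its output is always correct.

The algorithm does not use balanced flows. It rests on three ideas.
\begin{itemize}
\item \emph{A scaling auction.} Prices that satisfy the equilibrium conditions with relative error $\eta$ are within relative error $O(n\eta)$ of equilibrium prices. Hence the error can be halved by an ascending auction in which each price rises $\tO(n)$ times. We call such an auction a \emph{phase}. It combines the outbidding of Garg and Kapoor~\cite{GK} with the cost scaling of Goldberg and Tarjan~\cite{GT}.
\item \emph{Learned periods.} A phase would cost $\tO(n^3)$ if each agent looked at each good after each price step. We let it look at an edge only periodically, with a random offset, and shorten the period of an edge whose neglect caused an error. In the standard form, a phase then costs $\tO(n^2)$, and only $O(n\log n)$ phases of the whole run go wrong. Scanning edges at different frequencies is the idea of weighted push-relabel~\cite{BBST}, where the frequencies come from an expander hierarchy; see~\cite{HJS} for related work on minimum cost flows. Our way of learning them is in the spirit of Clarkson's reweighting~\cite{Clarkson}.
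\item \emph{Skipping scales.} As in~\cite{Orlin,Vegh,GV}, we compute trial prices from a set of edges believed to be tight. We choose these edges as a random forest and find the accuracy of the trial prices by binary search over a list of candidates. A sampling argument of Karger, Klein, and Tarjan~\cite{KKT} and a lemma of Goemans on subset sums~\cite{Radzik} show that $O(n\log n)$ trials suffice in expectation.
\end{itemize}

Section~\ref{sec:prelim} proves the proximity bounds, and Section~\ref{sec:algorithm} states the algorithm. Sections~\ref{sec:phase}, \ref{sec:periods}, and~\ref{sec:rounds} analyze the three ideas in turn. Section~\ref{sec:ends} describes the first and the last step of the algorithm and proves the theorem.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm. Fix an agent, call it $1$, and let $\tau=(2n^2U)^{-4n}$. We perturb the market by giving agent $1$ an amount $\tau$ of every good of which it owns nothing. Afterwards \emph{the ownership edges connect all nodes}, if directions are ignored. The market graph remains strongly connected, and $k$ grows by at most a constant factor. From now on $k$ refers to the perturbed market, so $n-1\le k\le n^2$. We return to the original market in Section~\ref{ssec:rounding}.

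A \emph{price vector} $p$ assigns a positive number to every node. For an agent $i$, one should think of $p_i$ as the price of a unit of utility. For a utility edge $e=(i,j)$, let
\[ \rho_e(p)=\frac{p_j}{u_{ij}\,p_i}\qquad\text{and}\qquad s_e(p)=\ln\rho_e(p). \]
We call $s_e(p)$ the \emph{slack} of $e$, and we call $e$ \emph{tight} if its slack is zero. Logarithms of prices occur only in the analysis. The \emph{value} of an ownership edge $e=(j,i)$ is $w_e(p)=a_{ji}p_j$.

A flow assigns a number $f_e$ to every edge, and this number is nonnegative on utility edges. The \emph{excess} of a node is its inflow minus its outflow. In a \emph{circulation} all excesses are zero. For $\eta\ge0$, a pair $(p,f)$ is an \emph{$\eta$-equilibrium} if $f$ is a circulation and
\begin{align}
\exp(-\eta)\,w_e(p)\le f_e&\le \exp(\eta)\,w_e(p) &&\text{for all ownership edges $e$,}\label{E1}\\
s_e(p)&\le\eta &&\text{for all utility edges $e$ with $f_e>0$,}\label{E2}\\
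s_e(p)&\ge-\eta &&\text{for all utility edges $e$.}\label{E3}
\end{align}
The $0$-equilibria are the equilibria of the market, extended by $p_i=\min_j p_j/u_{ij}$ for the agents.

By pushing flow around undirected cycles of utility edges, we can make the flow-carrying utility edges of any circulation a forest. This leaves the ownership edges alone and takes $O(m\log n)$ operations with dynamic trees~\cite{ST,GGT}.

For the analysis, fix a $0$-equilibrium $(p^*,f^*)$ with $p^*_1=1$ whose flow-carrying utility edges form a forest $T^*$. Let $s^*_e=s_e(p^*)$. For a price vector $p$, we write
\[ z_v=\ln(p_v/p^*_v)\qquad\text{and}\qquad d(p)=\max_v z_v-\min_v z_v, \]
and call $d(p)$ the \emph{error} of $p$. For a utility edge $e=(i,j)$,
\begin{equation}\label{slack}
s_e(p)=s^*_e+z_j-z_i,\qquad\text{and hence}\qquad \abs{s_e(p)-s^*_e}\le d(p).
\end{equation}

The next lemma compares two flows across a level set of $z$, as is done in~\cite{GV} to reveal edges. The essential point for us is that negative slack matters only on the edges of $T^*$.

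\begin{lemma}\label{proximity}
Let $p$ be a price vector and $f$ a flow satisfying (\ref{E1}) and (\ref{E2}). Let $\theta_0\ge\min_v z_v$, and assume that all nodes with $z_v>\theta_0$ have nonnegative excess. Then
\[ \max_v z_v-\theta_0\le 2n\eta+\sum_{e\in T^*}\max(0,-s_e(p)). \]
\end{lemma}
\begin{proof}
Consider the intervals $[z_v-2\eta,z_v]$ for all nodes $v$ and the intervals $[z_j,z_i]$ for all $(i,j)\in T^*$ with $z_j<z_i$. By (\ref{slack}), their total length is the right-hand side. If the claim is false, some $\theta$ with $\theta_0<\theta<\max_v z_v$ lies in none of them. Let $S=\set{v}{z_v>\theta}$. This is a nonempty proper subset of the nodes, and $z_v>\theta+2\eta$ for $v\in S$. Let $I$ and $O$ be the total $f$-flow on the ownership edges entering and leaving $S$, and define $I^*$ and $O^*$ likewise for $f^*$.

No edge of $T^*$ leaves $S$, so $O^*\ge I^*$. Some ownership edge crosses the cut, so $O^*>0$. A utility edge entering $S$ has slack more than $2\eta$ by (\ref{slack}) and carries no $f$-flow. Since $S$ has nonnegative excess, $I\ge O$. On the other hand, the value of an ownership edge is proportional to the price of its tail. Therefore (\ref{E1}) gives
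\[ O>\exp(\theta+\eta)\,O^*\ge\exp(\theta+\eta)\,I^*\ge I, \]
a contradiction.
\end{proof}

\begin{corollary}\label{error}
If $(p,f)$ is an $\eta$-equilibrium, then $d(p)\le 3n\eta$.
\end{corollary}
\begin{proof} Take $\theta_0=\min_v z_v$ and use (\ref{E3}) and $\abs{T^*}<n$. \end{proof}

The \emph{imbalance} $b_p(S)$ of a node set $S$ is the total value of the ownership edges entering $S$ minus the total value of those leaving $S$. Note that $b_p(S)=\sum_{v\in S}b_p(\{v\})$ and that complementing $S$ changes the sign.

Let $F$ be a forest of utility edges; isolated nodes count as trees. We call $F$ \emph{complete} if the two ends of every edge of $T^*$ lie in the same tree of $F$. Let $\delta(F)=\max_{e\in F}s^*_e$. The \emph{basic prices} $q$ of $F$ are defined by the equations
\[ q_j=u_{ij}q_i \text{ for $(i,j)\in F$},\qquad b_q(K)=0\text{ for every tree $K$ of $F$},\qquad q_1=1. \]
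Systems of this form also appear in~\cite{DM,DGM}.

\begin{lemma}\label{basic}
A complete forest $F$ has unique basic prices $q$. They are positive, can be computed with $O(nk)$ operations, and satisfy $d(q)\le n\,\delta(F)$.
\end{lemma}
\begin{proof}
The equations for the edges of $F$ determine $q$ up to one factor per tree. Contract the trees. On the ownership edges of the contracted graph, $f^*$ is a strictly positive circulation. This graph is connected and therefore strongly connected. Thus the equations $b_q(K)=0$ say that the factors are stationary for an irreducible continuous-time Markov chain. Their solutions are the multiples of one positive vector.

These equations sum to zero. Replacing one of them by $q_1=1$ gives a nonsingular system $Ax=y$ with at most $n$ unknowns and $O(k)$ nonzero coefficients. In exact arithmetic, the conjugate gradient method~\cite{HS} solves $A^TAx=A^Ty$ in at most $n$ iterations of $O(k)$ operations each.

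For the error bound, let $z$ refer to $q$. An edge $e=(i,j)\in F$ has $z_i-z_j=s^*_e\le\delta(F)$. If $d(q)>n\delta(F)$, some $\theta$ strictly between $\min z$ and $\max z$ lies in none of the intervals $[z_j,z_i]$. Then $S=\set{v}{z_v>\theta}$ is a union of trees, and so $b_q(S)=b_{p^*}(S)=0$. In particular, some ownership edge leaves $S$. In passing from $p^*$ to $q$, the values of the leaving edges are multiplied by more than $\exp(\theta)$ and those of the entering edges by at most $\exp(\theta)$. Hence $b_q(S)<0$, a contradiction.
\end{proof}

\section{The Algorithm}\label{sec:algorithm}

Let $H$ be the smallest power of two with $H\ge 64n\log n$, and let $\Lambda=2000n^2k$. Figure~\ref{fig:algo} lists the algorithm. It maintains a triple $(p,f,D)$ such that
\begin{equation}\label{invariant}
(p,f)\text{ is a $\tfrac{D}{3n}$-equilibrium and } 0<D\le 1/\Lambda .
\end{equation}
Thus $d(p)\le D$. Part A establishes (\ref{invariant}), Part B drives $D$ down to $\tau$, and Part C extracts an exact solution. Parts A and C are treated in Section~\ref{sec:ends}. An iteration of the loop in Part B is a \emph{round}. A round makes two \emph{searches}, and a search runs $O(\log n)$ phases. We describe them from the inside out.

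\begin{figure}[t]
\centering
\fbox{\parbox{0.94\textwidth}{
\begin{tabbing}
xx\=xxx\=\kill
\textbf{Part A:} Compute $(p,f,D)$ satisfying (\ref{invariant});\\[0.3em]
\textbf{Part B:} Order the utility edges randomly; set all counters $\kappa_e$ to $0$ and $L$ to $\emptyset$;\\[0.2em]
\>\textbf{While} $D>\tau$\\[0.2em]
\>\>Let $F$ be the minimum spanning forest of $\set{e}{\rho_e(p)\le1+2D}$;\\[0.2em]
\>\>Compute the basic prices $q$ of $F$;\\[0.2em]
\>\>Let $(p^1,f^1,D_1)=\Search(q)$, and scale $p^1$ and $f^1$ so that $p^1_1=1$;\\[0.2em]
\>\>Compute a set $S$ from $q$ and $f^1$ by Lemma~\ref{cut}, and add $\beta=\abs{b_q(S)}$ to $L$;\\[0.2em]
\>\>Let $(p^2,f^2,D_2)=\Search(q)$;\\[0.2em]
\>\>Replace $(p,f,D)$ by the triple $(p^t,f^t,D_t)$ with the smaller $D_t$;\\[0.2em]
\>\textbf{EndWhile}\\[0.3em]
\textbf{Part C:} Turn $(p,f)$ into an equilibrium of the original market.
\end{tabbing}}}
\caption{The algorithm. Minimum spanning forests refer to the random order. If a search aborts, the round ends at once and $(p,f,D)$ is not changed.}\label{fig:algo}
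\end{figure}

\subsection{Phases.}

Every utility edge $e$ has an integer \emph{counter} $\kappa_e$ and a \emph{period} $\pi_e=H/2^{\lfloor \kappa_e/H\rfloor}$. Counters are never reset. We will see that periods never drop below one.

The input of $\Phase(p,\Delta)$ is a price vector $p$ and a guess $\Delta\in(0,H/4]$ for its error. Let $\gamma=1+4\Delta/H$. We first reset the price of every agent $i$ to $\min_j p_j/u_{ij}$ and call the resulting vector $p^0$. Every node $v$ has a \emph{label} $\ell_v$, initially zero, and its current price is $p_v=p^0_v\gamma^{\ell_v}$. Initially $f_e=w_e(p^0)$ on the ownership edges and $f_e=0$ on the utility edges. For every utility edge $e$, we draw an \emph{offset} $o_e\in\{0,\ldots,\pi_e-1\}$ uniformly and independently.

When an agent $i$ obtains a label $t\in\{0,\ldots,H-1\}$, it places a \emph{bid} on each utility edge $e=(i,j)$ with $t\equiv o_e \pmod{\pi_e}$. The \emph{limit} of this bid is $u_{ij}p^0_i\gamma^t$. The bid is \emph{open} as long as $p_j$ is at most the limit, and \emph{closed} otherwise. Bids carry flow, and $f_e$ is the total flow on the bids placed on $e$. Flow is moved along three kinds of \emph{admissible arcs}:
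\begin{enumerate}
\item an open bid, from the agent to the good, with infinite capacity;
\item a closed bid with positive flow, from the good back to the agent, with that flow as capacity;
\item an ownership edge with $f_e<w_e(p)$, with capacity $w_e(p)-f_e$.
\end{enumerate}
We push flow along paths of admissible arcs that start in a node with positive excess, never pushing more than this excess. We may also push flow around cycles of admissible arcs. A node with positive excess and no outgoing admissible arc is \emph{relabeled}: its label grows by one. The order of these steps is fixed in Lemma~\ref{cost}. The phase \emph{succeeds} when no node has positive excess, and then returns the current $(p,f)$. It \emph{fails} as soon as a label reaches $H$.

In either case we update the counters. In terms of the final labels, the \emph{lag} of a utility edge $e=(i,j)$ is
\begin{equation}\label{lag}
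r_e=\bigl|\set{t\in\mathbb{Z}}{0\le t<\ell_i\text{ and } u_{ij}p^0_i\gamma^t\ge p^0_j\gamma^{\ell_j}}\bigr| .
\end{equation}
It counts the earlier labels of $i$ at which a bid on $e$, had it been placed, would still be open. We add $r_e$ to $\kappa_e$.

\subsection{Searches.}

The set $L$ holds the imbalances recorded so far. The \emph{defects} of $q$ are the numbers
\[ \abs{\rho_e(q)-1}\quad\text{for utility edges $e$},\qquad\quad \beta/w_e(q)\quad\text{for $\beta\in L$ and ownership edges $e$}. \]
The \emph{candidates} are $\tau$, $3nD$, and all numbers $8nc\in[\tau,3nD]$ where $c$ is a defect.

$\Search(q)$ first runs $\Phase(q,3nD)$ and aborts if it fails. Then it performs a binary search on the sorted candidates, running $\Phase(q,\Delta)$ for each candidate $\Delta$ that it probes. It ends with a candidate $\Delta$ whose phase has succeeded, such that either $\Delta=\tau$ or the phase for the next smaller candidate has failed. This does not require the outcomes to be monotone.

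Let $J=\lceil\log(12n\Lambda)\rceil$. Starting from the prices returned for $\Delta$, the search runs $J$ more phases with the guesses $\Delta/2,\Delta/4,\ldots,\Delta/2^J$, each on the prices returned by its predecessor. It aborts if one of them fails. Otherwise it returns the output of the last phase together with the number $D'=\Delta/\Lambda$. Observe that $D'\le 3nD/\Lambda<D$.

\subsection{Rounds.}

A round tries to push $D$ below the error of $q$, which may be far smaller than $D$. A search achieves this if some defect is of about the size of that error. Between its two searches, the round adds a number to $L$ that is meant to supply such a defect. It comes from the following lemma.

\begin{lemma}\label{cut}
Let $q$ be a price vector, let $w_e=w_e(q)$, and let $f$ be a circulation with $\abs{f_e-w_e}\le\theta w_e$ on all ownership edges. With $O(nk+m\log n)$ operations, and without knowing $\theta$, we can find a node set $S$ and an ownership edge $h$ such that, for $c=\abs{b_q(S)}/w_h$:
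\begin{enumerate}
\item[(a)] $c\le k\theta$, and $w_e\le w_h$ for every ownership edge $e$ with exactly one end in $S$;
\item[(b)] some circulation $f'$ satisfies $\abs{f'_e-w_e}\le c\,w_e$ on all ownership edges and uses only utility edges that are used by $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Make the flow-carrying utility edges a forest $T$. Give its edges infinite weight and every ownership edge $e$ the weight $w_e$. Let $R$ be a maximum weight spanning tree on these edges.

As long as an ownership edge $e\notin R$ has $f_e\ne w_e$, push flow around the cycle in $R+e$ so that $f_e$ moves towards $w_e$. Stop when $f_e=w_e$ or when the flow on a utility edge is about to become negative. In the second case, delete this utility edge for good and reconnect $R$ with a heaviest ownership edge across the resulting cut. Then $R$ is again a maximum weight spanning tree. There are at most $k+n$ pushes of cost $O(n)$ and at most $n$ reconnections of cost $O(k)$. Let $f'$ be the final circulation.

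Ownership edges never leave $R$. Therefore the total amount pushed on behalf of an edge $e$ is at most $\theta w_e$. All ownership edges on its cycles have weight at least $w_e$. It follows that $\abs{f'_e-w_e}\le k\theta w_e$ for every ownership edge $e$.

If $f'_e=w_e$ for all ownership edges, take $S=\emptyset$ and any $h$. Otherwise let $h$ maximize $\abs{f'_h-w_h}/w_h$. Then $h\in R$, and we let $S$ be one side of $R-h$. Every other flow-carrying edge $e$ across this cut is an ownership edge with $f'_e=w_e\le w_h$. Flow conservation gives $\abs{b_q(S)}=\abs{f'_h-w_h}$, and both claims follow.
\end{proof}

\section{The Analysis of a Phase}\label{sec:phase}

Let $g=\ln\gamma$. Then $2\Delta\le Hg\le4\Delta$. We call a phase \emph{good} if $\sum_{e\in T^*}r_e\le H/16$, and \emph{bad} otherwise. The algorithm cannot tell which case holds, and it does not need to.

\subsection{Accuracy.}

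\begin{lemma}\label{invariants}
At the end of a phase, (\ref{E1}) and (\ref{E2}) hold with $\eta=g$, all nodes with negative excess have label zero, and $s_e(p)\ge-g\min(r_e+1,H)$ for all utility edges. None of the labels $t$ counted in (\ref{lag}) is congruent to $o_e$ modulo $\pi_e$. In particular, $r_e<\pi_e$.
\end{lemma}
\begin{proof}
A good is relabeled only when its ownership edges are saturated and the closed bids on it are empty. So $w_e(p)/\gamma\le f_e\le w_e(p)$ at all times. Also, if a bid on $(i,j)$ carries flow, then $p_j$ is at most $\gamma$ times its limit, and the limit is at most $u_{ij}p_i$. This proves (\ref{E1}) and (\ref{E2}). Only nodes with positive excess are relabeled, and a nonnegative excess never becomes negative. This proves the second claim.

Let $e=(i,j)$. Since $s_e(p^0)\ge0$, we have $s_e(p)\ge-g\ell_i\ge-gH$. The labels counted in (\ref{lag}) are $\ell_i-r_e,\ldots,\ell_i-1$. If $r_e=\ell_i$, the third claim follows. Otherwise $t=\ell_i-r_e-1$ is nonnegative and not counted, which means $s_e(p)>-g(r_e+1)$.

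Finally, if $i$ had bid on $e$ at a counted label $t$, the bid would have stayed open until the end, and $i$ could not have passed from label $t$ to label $t+1$.
\end{proof}

As $r_e<\pi_e\le H$, a phase at most halves a period, and an edge of period one has lag zero. So the periods remain positive integers.

\begin{lemma}\label{phase}
Consider a call $\Phase(p,\Delta)$.
\begin{enumerate}
\item[(a)] If it succeeds, its output is a $4\Delta$-equilibrium.
\item[(b)] If it is good and succeeds, its output has error at most $\Delta/2$.
\item[(c)] If it is good and fails, its input has error more than $\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The excesses sum to zero, so a successful phase ends with a circulation. Thus (a) follows from Lemma~\ref{invariants} and $Hg\le4\Delta$.

At the end of a good phase, the right-hand side in Lemma~\ref{proximity} is at most
\[ 2ng+g\sum_{e\in T^*}(r_e+1)\le(3n+H/16)\,g\le Hg/8 . \]
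For (b), apply that lemma with $\theta_0=\min_v z_v$ and note that $Hg/8\le\Delta/2$.

For (c), let $z^0_v=\ln(p^0_v/p^*_v)$. Every agent $i$ has a positive income and hence $p^*_i=\min_j p^*_j/u_{ij}$. So $z^0_i$ lies between the smallest and the largest $z^0_j$ of a good, and the error of the input is at least $d(p^0)$. Let $\theta_0=\max_v z^0_v$. The node that reached label $H$ has positive excess, so there are nodes with negative excess. All of them have label zero and hence $z_v\le\theta_0$. Thus Lemma~\ref{proximity} applies. The node with label $H$ has $z_v\ge\theta_0-d(p^0)+Hg$. We conclude that $d(p^0)\ge 7Hg/8>\Delta$.
\end{proof}

\subsection{Cost.}

Let $Y=\sum_e 2^{\kappa_e/H}/H$, where the sum is over the utility edges. The term for $e$ lies between $1/\pi_e$ and $2/\pi_e$.

\begin{lemma}\label{cost}
A phase can be carried out with $O(H(Y+k)\log n)$ operations.
\end{lemma}
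\begin{proof}
There are at most $\sum_e H/\pi_e\le HY$ potential bids, and we distribute them in advance into buckets indexed by agent and label. Every good keeps its open bids in a heap ordered by limit. Regard an ownership edge as a new arc after each relabeling of its tail. Then there are at most $2HY+Hk$ arcs, and each is admissible during a single interval of time.

We use dynamic trees~\cite{ST} in the manner of~\cite{GT}. We maintain a rooted forest of admissible arcs, directed towards the roots, and remove an arc from it only when it ceases to be admissible. Let $v$ be a node with positive excess.
\begin{itemize}
\item If $v$ is not a root, we push as much as possible from $v$ to its root.
\item If $v$ is a root with an admissible arc into another tree, we link along this arc.
\item If $v$ is a root with an admissible arc into its own tree, we push as much as possible around the resulting cycle. The amount is finite, because all arcs out of goods have finite capacity.
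\item If $v$ has no outgoing admissible arc, we relabel it.
\end{itemize}
For a root we inspect just one admissible arc. Each step and each removal of an arc costs $O(\log n)$ amortized operations.

An arc is linked at most once. A push either saturates an arc, which ends its admissibility, or takes all excess from a non-root. A non-root with positive excess arises only from a link. There are at most $nH=O(kH)$ relabelings. So the number of steps is $O(H(Y+k))$. Finally, each of the $m\le HY$ lags is found by binary search in a table of the powers of $\gamma$.
\end{proof}

\section{The Evolution of the Periods}\label{sec:periods}

Short periods make phases good, and long periods make them cheap. We show that the counters provide both. The statements of this section refer to the phases of Part B.

\begin{lemma}\label{bad}
The total number of bad phases is $O(n\log n)$.
\end{lemma}
\begin{proof}
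A counter grows by less than $H$ in a phase, and it stops growing when the period is one. Hence $\kappa_e<H(\log H+1)$ at all times. A bad phase adds more than $H/16$ to $\sum_{e\in T^*}\kappa_e$. So there are at most $16n(\log H+1)$ bad phases.
\end{proof}

Any single edge may have a lag comparable to its period. The next lemma shows that this happens to only about $n\log n$ edges at a time. The reason is that all $m$ lags are determined by the $n$ final labels.

\begin{lemma}\label{mass}
Initially $Y\le n$. Whatever has happened before a phase, the expected increase of $Y$ in the phase is at most $2$.
\end{lemma}
\begin{proof}
Initially $Y=m/H\le n$. Fix the history before the phase. This fixes $p^0$, $\gamma$, and the periods. For every vector $\ell\in\{0,\ldots,H\}^n$, define $r_e(\ell)$ by (\ref{lag}) and let $Z(\ell)=\sum_e r_e(\ell)/\pi_e$. Call $\ell$ \emph{compatible} with the offsets if, for every $e$, none of the $r_e(\ell)$ consecutive labels counted in (\ref{lag}) is congruent to $o_e$ modulo $\pi_e$. The offsets are independent, so a fixed $\ell$ is compatible with probability
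\[ \prod_e\max\bigl(0,\,1-r_e(\ell)/\pi_e\bigr)\le\exp(-Z(\ell)). \]
The final label vector is compatible by Lemma~\ref{invariants}. Let $Z$ be its value. A union bound over the $(H+1)^n$ vectors gives
\[ \Pr\bigl[Z\ge n\ln(H+1)+x\bigr]\le\exp(-x)\qquad\text{for all $x\ge0$.} \]
Hence $\mathrm{E}[Z]\le n\ln(H+1)+1\le H$. Since $2^x\le1+x$ for $0\le x\le1$, the term for $e$ in $Y$ grows by at most $(2/\pi_e)(r_e/H)$. Thus $Y$ grows by at most $2Z/H$.
\end{proof}

\section{The Number of Rounds}\label{sec:rounds}

We call a round \emph{clean} if all its phases are good. We will see that a clean round either is the last one, or passes the slack of one of a few critical edges, or discovers a new order of magnitude among the imbalances of $p^*$. We begin with two facts about rounds and searches.

\begin{lemma}\label{round}
Every round maintains (\ref{invariant}) and does not increase $D$. The set $E'=\set{e}{\rho_e(p)\le1+2D}$ satisfies
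\[ \set{e}{s^*_e\le D/2}\subseteq E'\subseteq\set{e}{s^*_e\le3D}. \]
The forest $F$ is complete, $\delta(F)\le3D$, and $d(q)\le3nD$.
\end{lemma}
\begin{proof}
By Lemma~\ref{phase}(a), a search that does not abort returns a $4\Delta/2^J$-equilibrium, and $4\Delta/2^J\le D'/(3n)$. This holds even if its phases are bad. Also $D'<D$. The inclusions follow from (\ref{slack}), $d(p)\le D$, and $3D/2\le\ln(1+2D)\le2D$. In particular $T^*\subseteq E'$, so $F$ is complete, and Lemma~\ref{basic} bounds $d(q)$.
\end{proof}

\begin{lemma}\label{search}
In a clean round no search aborts. If a search in a clean round returns $D'\ge\tau$, then $d(q)>\tau$ and
\begin{equation}\label{defect}
D'\le 8nc/\Lambda\qquad\text{for every defect $c\ge d(q)/(8n)$ of this search.}
\end{equation}
\end{lemma}
\begin{proof}
The first phase succeeds by Lemma~\ref{phase}(c), as $d(q)\le3nD$. By Lemma~\ref{phase}(b) and (c) and induction, each of the last $J$ phases starts with an error no larger than its guess and succeeds.

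If $D'\ge\tau$, then $\Delta>\tau$. So the phase for the next smaller candidate $\Delta^-$ has failed, and $d(q)>\Delta^-\ge\tau$. Let $c$ be a defect with $8nc\ge d(q)$. Then $8nc$ exceeds $3nD$ or is a candidate larger than $\Delta^-$. In both cases $8nc\ge\Delta=\Lambda D'$.
\end{proof}

Consider a clean round other than the last one. We call it a \emph{forest round} if $\min(D_1,D_2)<\delta(F)/18$, and a \emph{cut round} otherwise.

\subsection{Forest Rounds.}

Number the utility edges $e_1,\ldots,e_m$ by nondecreasing $s^*_e$, breaking ties in a fixed way. Let $\MSF$ denote the minimum spanning forest with respect to the random order. We call $e_t$ \emph{critical} if $e_t\in\MSF(\{e_1,\ldots,e_t\})$. Let $X$ be the number of critical edges. For a given market it depends only on the random order. The next proof is the sampling argument of~\cite{KKT}.

\begin{lemma}\label{critical}
$\mathrm{E}[X]\le1+n\ln m$.
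\end{lemma}
\begin{proof}
Think of the order as induced by independent uniform weights in $[0,1]$. Let $P_t(x)$ be the probability that the ends of $e_t$ are not connected by the edges of weight less than $x$ among $e_1,\ldots,e_{t-1}$. Then $e_t$ is critical with probability $\int_0^1P_t(x)\,dx$.

Fix $x$ and insert the edges of weight less than $x$ into an empty graph in the order $e_1,e_2,\ldots$. With probability $xP_t(x)$, the edge $e_t$ is inserted and merges two components. There are fewer than $n$ merges, so $\sum_tP_t(x)\le n/x$. Hence $\mathrm{E}[X]\le\int_0^1\min(m,n/x)\,dx\le1+n\ln m$.
\end{proof}

\begin{lemma}\label{forest}
There are at most $X$ forest rounds.
\end{lemma}
\begin{proof}
Consider a forest round, let $D$ be the value at its start, and let $\delta=\delta(F)$. Then $0<\delta\le3D$. We claim that some critical edge $e$ has $\delta/6\le s^*_e\le3D$.

Let $P=\set{e}{s^*_e<\delta/6}$ and $P'=\set{e}{s^*_e\le3D}$. Both are prefixes of $e_1,\ldots,e_m$, and $P\subseteq E'\subseteq P'$ by Lemma~\ref{round}. Extending a prefix by a noncritical edge does not change its minimum spanning forest. If the claim were false, we would have $\MSF(P')=\MSF(P)\subseteq E'$, and therefore $F=\MSF(E')=\MSF(P)\subseteq P$. This contradicts the definition of $\delta$.

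We charge the round to such an edge $e$. The new value of $D$ is less than $\delta/18$, so $s^*_e>3D$ holds in all later rounds. Thus $e$ is never charged again.
\end{proof}

\subsection{Cut Rounds.}

\begin{lemma}\label{new}
Let $S$ and $\beta=\abs{b_q(S)}$ be computed in a cut round. Then $\beta>0$ and
\[ \beta/2\le\abs{b_{p^*}(S)}\le3\beta/2 . \]
At the start of the round, $L$ contains no number from $[\beta/6,6\beta]$.
\end{lemma}
\begin{proof}
Write $d=d(q)$. The round is not the last one, so $D_1,D_2>\tau$. By Lemma~\ref{search}, $d>0$ and (\ref{defect}) holds for both searches. By Lemma~\ref{basic} and the definition of a cut round,
\begin{equation}\label{close}
d\le n\delta(F)\le18n\min(D_1,D_2).
\end{equation}
Let $\varepsilon=20nD_1$. Since $D_1\le1/\Lambda$, we have $d\le\varepsilon\le1/(100nk)$. The numbers $\ln(p^1_v/q_v)$ lie in an interval of length $D_1+d\le19nD_1$, and this interval contains zero because $p^1_1=q_1$. It follows that $(q,f^1)$ is an $\varepsilon$-equilibrium.

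We first show that the slacks at $q$ are too small to account for its error. Let $e$ be a utility edge with $f^1_e>0$ or $s_e(q)<0$. Then $\abs{s_e(q)}\le\varepsilon$, so the defect $c_e=\abs{\rho_e(q)-1}$ is at most $2\varepsilon$. Thus $8nc_e/\Lambda\le320n^2D_1/\Lambda<D_1$, and (\ref{defect}) for the first search forces $c_e<d/(8n)$. Hence $\abs{s_e(q)}\le2c_e<d/(4n)$.

Next, Lemma~\ref{cut} applies with $\theta=2\varepsilon$. Let $h$, $f'$, and $c=\beta/w_h(q)$ be as in that lemma. Then
\begin{equation}\label{cupper}
c\le2k\varepsilon=40nkD_1\le1/2 .
\end{equation}
By Lemma~\ref{cut}(b) and the preceding paragraph, $(q,f')$ is an $\eta$-equilibrium for $\eta=\max(2c,\,d/(4n))$. Corollary~\ref{error} gives $d\le\max(6nc,\,3d/4)$. Therefore $c\ge d/(6n)$, and in particular $\beta>0$.

In the second search, $c$ is a defect. So (\ref{defect}) and (\ref{close}) improve the lower bound to
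\begin{equation}\label{clower}
c\ge\frac{\Lambda D_2}{8n}\ge\frac{\Lambda d}{144n^2}\ge4kd .
\end{equation}
Since $q_1=p^*_1$, every ownership edge has $\abs{w_e(p^*)-w_e(q)}\le2d\,w_e(q)$. With Lemma~\ref{cut}(a) and (\ref{clower}),
\[ \abs{b_{p^*}(S)-b_q(S)}\le2kd\,w_h(q)\le\beta/2 . \]

Finally, suppose that some $\beta'\in[\beta/6,6\beta]$ was in $L$ at the start of the round. Then $c'=\beta'/w_h(q)$ was a defect of the first search. We have $c'\le6c$, and $c'\ge c/6\ge d/(8n)$ by (\ref{clower}). Now (\ref{defect}) and (\ref{cupper}) give
\[ D_1\le48nc/\Lambda\le1920n^2kD_1/\Lambda<D_1, \]
a contradiction.
\end{proof}

The following lemma is due to Goemans; see Radzik~\cite{Radzik}. We include its short proof.

\begin{lemma}[\cite{Radzik}]\label{goemans}
Let $b\in\mathbb{R}^n$, write $b(S)=\sum_{v\in S}b_v$, and let $S_1,\ldots,S_t$ be sets with $b(S_1)>0$ and $b(S_{r+1})\ge2b(S_r)$ for $r<t$. Then $t=O(n\log n)$.
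\end{lemma}
\begin{proof}
The system $x(S_1)\ge1$, $x(S_{r+1})\ge2x(S_r)$ for $r<t$ is solved by a multiple of $b$. Its coefficients are integers of absolute value at most two. By Cramer's rule it has a solution with all $\abs{x_v}\le2^nn!$. Thus $2^{t-1}\le x(S_t)\le n2^nn!$.
\end{proof}

\begin{lemma}\label{rounds}
For every outcome of the random choices, the number of rounds is at most $X+O(n\log n)$. A round runs $O(\log n)$ phases.
\end{lemma}
\begin{proof}
By Lemma~\ref{new}, the numbers $\beta$ of any two cut rounds differ by a factor of more than six. So the corresponding numbers $\abs{b_{p^*}(S)}$ are positive and differ by a factor of at least two. We complement the sets $S$ with negative imbalance and apply Lemma~\ref{goemans}. It shows that there are $O(n\log n)$ cut rounds. There are at most $X$ forest rounds by Lemma~\ref{forest}, and $O(n\log n)$ rounds are not clean by Lemma~\ref{bad}.

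Each round adds at most one number to $L$, and $X\le m$. Hence the number of candidates is polynomial in $n$, and a binary search makes $O(\log n)$ probes. Also $J=O(\log n)$.
\end{proof}

\section{Initialization and Rounding}\label{sec:ends}

\subsection{The Initial Prices.}

Equilibrium prices can differ by a factor of $U^{\Omega(n)}$~\cite{CM}, so we cannot start from uniform prices. We first determine the prices up to a factor that depends only on $n$. The procedure contracts cycles, in the style of Edmonds' algorithm for optimum branchings~\cite{Edmonds}.

\begin{lemma}\label{start}
A price vector with error at most $H/4$ can be computed with $O(n^3)$ operations.
\end{lemma}
\begin{proof}
We maintain a price vector and a partition of the nodes into \emph{clusters} such that
\begin{enumerate}
\item[(i)] all slacks are nonnegative;
\item[(ii)] ownership edges between different clusters have value at most one;
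\item[(iii)] each cluster is strongly connected by tight utility edges and ownership edges of value at least one.
\end{enumerate}
Initially the clusters are singletons, goods have price $1/U$, and agents have price $1/U^2$.

While there is more than one cluster, we do the following. We declare all clusters unfrozen and raise the prices in the unfrozen clusters continuously by a common factor. A cluster freezes when an ownership edge leaving it has value one, or when a utility edge from it to a frozen cluster is tight. This preserves (i)--(iii).

Every cluster freezes. Suppose not, and let $W$ be the union of the clusters that never freeze. No ownership edge leaves any of these clusters, and no utility edge leaves $W$. By strong connectivity, $W$ contains all nodes. But then no ownership edge joins two clusters, although these edges connect the graph.

Now each cluster has an outgoing edge that caused it to freeze. These edges contain a cycle of clusters, which we merge. This preserves (iii). The freezing times are computed as in Dijkstra's algorithm with $O(n^2)$ operations, and there are fewer than $n$ merges.

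When an ownership edge $e$ becomes internal to a cluster, it has value at most one. By (iii), it lies on a directed simple cycle inside the cluster that consists of tight utility edges and ownership edges of value at least $w_e$. This remains true, because all prices in a cluster are scaled together. At the end, send $w_e$ units around this cycle for every ownership edge $e$. The resulting circulation uses only tight utility edges and has $w_e\le f_e\le kw_e$ on all ownership edges. So we have a $(\ln k)$-equilibrium, and the error is at most $3n\ln k\le H/4$.
\end{proof}

Part A continues with phases for $\Delta=H/4,H/8,\ldots$, each on the output of its predecessor, until it has run one with $4\Delta\le1/(3n\Lambda)$. In these phases all periods are set to one and the counters are not used. All lags are then zero, so the phases are good. By Lemma~\ref{phase} they succeed, and the last output satisfies (\ref{invariant}) with $D=1/\Lambda$. There are $O(\log n)$ such phases, and Lemma~\ref{cost} applies to them with $m$ in place of $Y$. Thus Part A takes $O(n^3\log^3n)$ operations.

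\subsection{Removing the Perturbation.}\label{ssec:rounding}

\begin{lemma}\label{ratio}
Any two entries of $p^*$ differ by a factor of at most $(kU)^{n-1}$.
\end{lemma}
\begin{proof}
Otherwise there is a nonempty proper node set $S$, with smallest price $x$, such that all prices outside $S$ are less than $x/(kU)$. A utility edge $(i,j)$ has $p^*_j\ge p^*_i$, and a tight one has $p^*_j\le Up^*_i$. So no utility edge leaves $S$, and no tight utility edge enters $S$. The original market graph is strongly connected, so one of its ownership edges leaves $S$. It carries at least $x$ units of $f^*$. The at most $k$ ownership edges entering $S$ carry less than $x$ units together, a contradiction.
\end{proof}

\begin{lemma}\label{finish}
From a $\frac{\tau}{3n}$-equilibrium $(p,f)$ of the perturbed market, an exact equilibrium of the original market can be computed with $O(n^3)$ operations.
\end{lemma}
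\begin{proof}
Make the flow-carrying utility edges a forest $T$, and scale $(p,f)$ so that the smallest price is one. By Corollary~\ref{error} and Lemma~\ref{ratio}, all prices are at most $P=(n^2U)^n$. Consider the following linear system in prices $x_v$ and flows $y_e$, $e\in T$:
\begin{itemize}
\item $x\ge1$ and $y\ge0$;
\item $x_j\ge u_{ij}x_i$ for all utility edges $(i,j)$, with equality on $T$;
\item $y$ and the values $a_{ji}x_j$ of the \emph{original} ownership edges form a circulation.
\end{itemize}
Its solutions are equilibria of the original market. Write it as $A\xi\le b$. It has fewer than $2n$ variables, and its entries are integers of absolute value at most $nU$. The point given by $(p,f)$ violates each inequality by at most $2nUP\tau$.

Suppose that the system is infeasible. By Farkas' lemma and Cramer's rule, there is an integral $\lambda\ge0$ with $\lambda^TA=0$ and $\lambda^Tb\le-1$ that has at most $2n$ nonzero entries, each at most $(2n^2U)^{2n}$. Then every point violates some inequality by at least $1/(2n(2n^2U)^{2n})$. This exceeds $2nUP\tau$ by the choice of $\tau$. Hence the system has a solution $(x,y)$.

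Call the connected components of the graph formed by $T$ and the original ownership edges \emph{classes}. The first paragraph of the proof of Lemma~\ref{basic} applies to each class, with $(x,y)$ in the role of $(p^*,f^*)$. So the equations of the system determine $x$ up to one positive factor per class, and we compute it in this sense by Gaussian elimination. The inequalities $x_j\ge u_{ij}x_i$ are bounds on the ratios of these factors. They have a solution, and the multiplicative version of the Bellman-Ford algorithm finds one. Since $T$ is a forest, the prices determine the flow. On each class it is a positive multiple of $y$, and hence it is nonnegative.
\end{proof}

\subsection{The Running Time.}

An algorithm is strongly polynomial if its number of additions, subtractions, multiplications, divisions, and comparisons is polynomial in the number of input integers, and if all numbers it computes have polynomial size. The size of a rational number is its bitlength in lowest terms.

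\begin{lemma}\label{size}
All numbers computed by the algorithm have size polynomial in $n$ and $\log U$.
\end{lemma}
\begin{proof}
In Lemma~\ref{start}, after all clusters have frozen, each price is tied to the constant one by a chain of at most $n$ equations of the forms $p_j=u_{ij}p_i$, $w_e=w_{e'}$, and $w_e=1$. So it is a product of $O(n)$ utilities, endowments, and their inverses.

Basic prices solve a linear system that depends only on the market and on a forest, so they have polynomial size. The $t$-th conjugate gradient iterate minimizes a quadratic function over a Krylov space with a basis of polynomial size. By Cramer's rule it has polynomial size, and so does its residual $v_t$. The search directions are $\|v_t\|^2\sum_{t'\le t}v_{t'}/\|v_{t'}\|^2$ and hence have polynomial size as well.

The elements of $L$ and the defects are computed directly from basic prices. Each value of $D$ is $1/\Lambda$, $\tau/\Lambda$, or $8nc/\Lambda$ for a defect $c$, multiplied by at most one factor $3n/\Lambda$ per round. So $D$, $\Delta$, and $\gamma$ have polynomial size. Every search starts afresh from basic prices. A price in a search or in Part A is therefore a starting price times $O(\log n)$ factors, each of the form $1/u_{ij}$ or $\gamma^t$ with $t\le H$.

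The flows in a phase are integral combinations of the $O(kH)$ values that the ownership edges take in this phase. They are bounded by the sum of these values, because agents never have negative excess. Any larger number can serve as infinite capacity. The procedure of Lemma~\ref{cut} only adds and subtracts given flows and values, in a polynomial number of steps. Part C uses Gaussian elimination and products along paths.
\end{proof}

\begin{theorem}\label{main}
There is a strongly polynomial Las Vegas algorithm that computes an exact equilibrium of a strongly connected linear Arrow-Debreu market with $n$ agents and goods and $k$ nonzero endowments in an expected number of
\[ O(n^3\log^6n+n^2k\log^4n) \]
arithmetic operations. In particular, $O(n^3\log^6n)$ operations suffice if every agent owns one good.
\end{theorem}
\begin{proof}
The algorithm terminates by Lemma~\ref{rounds}. Its output is an equilibrium by Lemmas~\ref{round} and~\ref{finish}, and Lemma~\ref{size} bounds the size of the numbers. The number $\tau$ is obtained by repeated squaring. Parts A and C take $O(n^3\log^3n)$ operations.

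By Lemma~\ref{critical} and Markov's inequality, the random order has $X\le2(1+n\ln m)$ with probability at least $1/2$. Fix such an order. By Lemma~\ref{rounds}, Part B has $O(n\log n)$ rounds and at most $N=O(n\log^2n)$ phases.

Outside its phases, a round computes a spanning forest, basic prices, and a cut, and it sorts $O(m+nk\log n)$ candidates twice. This takes $O(nk\log^2n)$ operations per round and $O(n^2k\log^3n)$ in total. By Lemma~\ref{mass}, the expected final value of the nondecreasing quantity $Y$ is at most $n+2N$. By Lemma~\ref{cost}, the expected cost of all phases is
\[ O\bigl(N\cdot H(N+k)\log n\bigr)=O(n^3\log^6n+n^2k\log^4n). \]
Thus, with probability at least $1/4$, the algorithm finishes within a fixed constant times this bound. We restart it with new random choices whenever it exceeds that limit. The expected number of attempts is at most four.
\end{proof}

\begin{thebibliography}{99}

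\bibitem{AD} K.~J. Arrow and G.~Debreu. Existence of an equilibrium for a competitive economy. \emph{Econometrica} 22, 1954.

\bibitem{BBST} A.~Bernstein, J.~Blikstad, T.~Saranurak, and T.-W. Tu. Maximum flow by augmenting paths in $n^{2+o(1)}$ time. In \emph{FOCS}, 2024. arXiv:2406.03648.

\bibitem{CM} B.~R. Chaudhury and K.~Mehlhorn. Combinatorial algorithms for general linear Arrow-Debreu markets. In \emph{FSTTCS}, 2018. arXiv:1810.01237.

\bibitem{Clarkson} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM} 42, 1995.

\bibitem{DGV} N.~R. Devanur, J.~Garg, and L.~A. V\'egh. A rational convex program for linear Arrow-Debreu markets. \emph{ACM Trans. Economics and Computation} 5, 2016.

\bibitem{DGM} R.~Duan, J.~Garg, and K.~Mehlhorn. An improved combinatorial polynomial algorithm for the linear Arrow-Debreu market. In \emph{SODA}, 2016. arXiv:1510.02694.

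\bibitem{DM} R.~Duan and K.~Mehlhorn. A combinatorial polynomial algorithm for the linear Arrow-Debreu market. \emph{Information and Computation} 243, 2015.

\bibitem{Eaves} B.~C. Eaves. A finite algorithm for the linear exchange model. \emph{J. Mathematical Economics} 3, 1976.

\bibitem{Edmonds} J.~Edmonds. Optimum branchings. \emph{J. Research of the National Bureau of Standards} 71B, 1967.

\bibitem{Gale} D.~Gale. The linear exchange model. \emph{J. Mathematical Economics} 3, 1976.

\bibitem{GV} J.~Garg and L.~A. V\'egh. A strongly polynomial algorithm for linear exchange markets. In \emph{STOC}, 2019. Full version: arXiv:1809.06266.

\bibitem{GK} R.~Garg and S.~Kapoor. Auction algorithms for market equilibrium. \emph{Mathematics of Operations Research} 31, 2006.

\bibitem{GGT} A.~V. Goldberg, M.~D. Grigoriadis, and R.~E. Tarjan. Use of dynamic trees in a network simplex algorithm for the maximum flow problem. \emph{Mathematical Programming} 50, 1991.

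\bibitem{GT} A.~V. Goldberg and R.~E. Tarjan. Finding minimum-cost circulations by successive approximation. \emph{Mathematics of Operations Research} 15, 1990.

\bibitem{HJS} B.~Haeupler, Y.~Jiang, and T.~Saranurak. Combinatorial minimum cost flow in almost-linear time on dense graphs. arXiv:2610.32556, 2026.

\bibitem{HS} M.~R. Hestenes and E.~Stiefel. Methods of conjugate gradients for solving linear systems. \emph{J. Research of the National Bureau of Standards} 49, 1952.

\bibitem{Jain} K.~Jain. A polynomial time algorithm for computing an Arrow-Debreu market equilibrium for linear utilities. \emph{SIAM J. Computing} 37, 2007.

\bibitem{JLSW} H.~Jiang, Y.~T. Lee, Z.~Song, and S.~C.-w. Wong. An improved cutting plane method for convex optimization, convex-concave games and its applications. In \emph{STOC}, 2020. arXiv:2004.04250.

\bibitem{KKT} D.~R. Karger, P.~N. Klein, and R.~E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{J. ACM} 42, 1995.

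\bibitem{Orlin} J.~B. Orlin. Improved algorithms for computing Fisher's market clearing prices. In \emph{STOC}, 2010.

\bibitem{Radzik} T.~Radzik. Fractional combinatorial optimization. In \emph{Handbook of Combinatorial Optimization}, Kluwer, 1998.

\bibitem{ST} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Computer and System Sciences} 26, 1983.

\bibitem{Vegh} L.~A. V\'egh. A strongly polynomial algorithm for a class of minimum-cost flow problems with separable convex objectives. \emph{SIAM J. Computing} 45, 2016.

\bibitem{Walras} L.~Walras. \emph{\'El\'ements d'\'economie politique pure}. 1874.

\bibitem{Ye} Y.~Ye. A path to the Arrow-Debreu competitive market equilibrium. \emph{Mathematical Programming} 111, 2008.

\end{thebibliography}

\end{document}
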